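\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fL}{\mathfrak L}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\sh}{\mathsf h}
\newcommand{\fml}{[\![\hbar]\!]}
\newcommand{\Uhg}{U_\hbar\g}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}

\title[Explicit isomorphisms in all types]{Explicit isomorphisms between quantum and classical enveloping algebras in all types}
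\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Appel and Gautam wrote down an algebra isomorphism between $U_\hbar\fsl_n$ and $U\fsl_n\fml$. We do the same for every complex semisimple Lie algebra. The images of the generators are expressed through a single function on $\h^*$. This function is either an ordered product of $\fsl_2$ series, analogous to Euler's product for the gamma function, or a matrix coefficient of a Drinfeld associator. The isomorphism has a semi--classical limit and preserves any prescribed nested family of Levi subalgebras, and no other family can be preserved. The second version is defined over $\Q$ when the associator is, and it extends to symmetrizable Kac--Moody algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
By a cohomological argument of Drinfeld \cite{D2}, the quantum group $\Uhg$ of a complex semisimple Lie algebra $\g$ is isomorphic to $U\g\fml$ as an algebra. Appel and Gautam \cite{AG} found formulae for such an isomorphism when $\g=\fsl_n$. They use the evaluation homomorphism of the Yangian, which is not available in other types.

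Here we give formulae for every $\g$. They are stated in Theorem \ref{ss:main}, and have the form
\begin{align*}
\varphi(F_i)&=\T(\lambda)\,f_i\,\T(\lambda-\alpha_i)^{-1}
&&\text{if }\lambda(h_i)=0,\\
\varphi(E_i)&=\frac{d_i\hbar}{q_i-q_i^{-1}}\,\T(\lambda)\,e_i\,\T(\lambda)^{-1}
&&\text{on vectors of weight $\nu$, if }(\lambda+\nu)(h_i)=-2,
\end{align*}
where $\T$ is one function $\h^*\to U\g\fml$, the same for all $i$.

\subsection{}
We give two choices for $\T$. In its simplest form, the first one is
\[
\T(\lambda)=\lim_{N\to\infty}N^{-\sh C}
\prod_{\substack{\alpha>0\\ 1\leqslant k\leqslant N\hgt\alpha}}^{\longleftarrow}
b_\alpha\Big((\lambda+\rho)(h_\alpha)+\frac{k}{d_\alpha\sh}\Big).
\]
Here $\sh=\hbar/2\pi\iota$, $C=\sum_{\alpha>0}d_\alpha f_\alpha e_\alpha$, the factors are ordered by $k/\hgt\alpha$, and
\begin{equation}\label{eq:b}
b_\alpha(t)=\sum_{m\geqslant0}\frac{f_\alpha^m e_\alpha^m}{m!\,(t-1)(t-2)\cdots(t-m)}.
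\end{equation}
The second one is a matrix coefficient of an arbitrary Drinfeld associator. These two choices play the role of the two series $G^\pm$ singled out in \cite{AG}, one a gamma function and the other rational.

The point of the construction is that the right--hand sides above do not change as $\lambda$ moves in the indicated hyperplanes. For $i\neq j$, the hyperplanes attached to $E_i$ and $F_j$ intersect, and at a common point the relation $[E_i,F_j]=0$ reduces to $[e_i,f_j]=0$. The relation between $E_i$ and $F_i$ is a computation in $\fsl_2$, and the Serre relations are then automatic.

\subsection{}
The three properties listed in \cite[\S1.4]{AG} extend as follows.
\begin{enumerate}
\item A rational associator gives an isomorphism defined over $\Q$.
\item The isomorphism can be adapted to any flag of Dynkin subdiagrams, and more generally to any nested family of connected ones. No isomorphism of this kind preserves a family which is not nested (Proposition \ref{ss:nested}).
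\item The isomorphism has a semi--classical limit, so it quantizes a formal Poisson isomorphism $\g^*\to G^*$.
\end{enumerate}
With an associator, the formulae are also valid for symmetrizable Kac--Moody algebras, after completion (Theorem \ref{ss:KM}).

\subsection{}
We now describe the closest earlier work. Xu \cite{X1} obtained the generators of $U_q\mathfrak{gl}_n$ from quantum Stokes matrices and outlined an extension to the classical types; see \cite{LWX} for $\mathfrak{gl}(m|n)$. For arbitrary $\g$, the dynamical KZ equations give a Hopf algebra structure on $U\g\fml$ which is isomorphic to $\Uhg$ \cite{TL2,TLX}. Kazhdan--Lusztig \cite{KL} and Etingof--Kazhdan \cite{EK} turn classical modules into quantum ones by means of an associator. In particular, \cite{EK} proves that an isomorphism of completions exists in the Kac--Moody case. The existence of isomorphisms adapted to nested families goes back to Toledano Laredo \cite{TL1}. To our knowledge, formulae for the images of the generators have not been given for simple Lie algebras outside type $\mathsf A$.

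Our proof does not use these theorems, but it borrows several ideas. The operators of Section \ref{s:ass} are modelled on those of \cite{KL,EK}, and their parabolic versions on \cite{ATL}. The series \eqref{eq:b} are, up to normalization, the building blocks of Zhelobenko's cocycles \cite{Zh} and of the dynamical Weyl group \cite{TV,EV}. Their finite products over affine roots occur in the difference equations of Tarasov and Varchenko \cite{TV}.

\subsection{}
The closed product above has non--rational coefficients in general. Our formula over $\Q$ takes as input a rational associator. This series does not depend on $\g$ and can be computed degree by degree \cite{D3}, but we know no closed expression for it. For $\fsl_n$, we do not claim that $\varphi$ coincides with the map of \cite{AG}, and we do not discuss the conjecture stated there.

\subsection{Outline of the paper}
Section \ref{s:main} states the main theorem and reduces the construction of $\varphi$ to four axioms. After some preparation in Section \ref{s:verma}, the axioms are verified for the two choices of $\T$ in Sections \ref{s:euler} and \ref{s:ass}. Section \ref{s:sc} treats the semi--classical limit. Section \ref{s:compl} treats nested families and Kac--Moody algebras.

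\section{The isomorphism between $\Uhg$ and $U\g\fml$}\label{s:main}

In this section, we define $\varphi$, work out the case of $\fsl_2$, and deduce the general case from it.

\subsection{Notations}
Let $\g=\n^-\oplus\h\oplus\n^+$, with positive roots $R$, simple roots $\{\alpha_i\}_{i\in I}$ and Weyl vector $\rho$. Fix an invariant form for which the numbers $d_\alpha=(\alpha,\alpha)/2$ are positive integers. Let $e_\alpha,f_\alpha,h_\alpha$ be the $\fsl_2$--triples of a Chevalley basis. We abbreviate the subscript $\alpha_i$ to $i$, and put $a_{ij}=\alpha_j(h_i)$.

For $J\subset I$, let $\g_J$ be generated by $\{e_j,f_j\}_{j\in J}$, with positive roots $R_J$ and nilpotent subalgebras $\n_J^\pm$. Let $\fl_J=\h+\g_J$, and let $M_J(\lambda)$ be the Verma module of $\fl_J$ with highest weight vector $v_\lambda$. Unless otherwise stated, $V$ is a finite--dimensional $\g$--module with weight spaces $V[\nu]$. Identities in $U\g$ may be checked on such modules.

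An order on a system of positive roots is \emph{convex} if it lists the root hyperplanes as they are crossed by a minimal gallery from the antidominant to the dominant chamber. A convex order restricts to a convex order on any root subsystem.

\subsection{Quantum group}
Put $q=e^{\hbar/2}$, $q_i=q^{d_i}$ and
\[
S_i(z)=\frac{q_i^z-q_i^{-z}}{d_i\hbar z},\qquad
[z]_i=\frac{q_i^z-q_i^{-z}}{q_i-q_i^{-1}}=\frac{zS_i(z)}{S_i(1)}.
\]
The algebra $\Uhg$ is topologically generated over $\C\fml$ by the abelian Lie algebra $\h$ and elements $E_i,F_i$ of weights $\pm\alpha_i$. The relations are
\begin{equation}\label{eq:EF}
[E_i,F_j]=\delta_{ij}[h_i]_i
\end{equation}
and the quantum Serre relations, for $i\neq j$ and $Y\in\{E,F\}$:
\[
\sum_{s=0}^{1-a_{ij}}(-1)^s\genfrac{[}{]}{0pt}{}{1-a_{ij}}{s}_iY_i^{1-a_{ij}-s}Y_jY_i^s=0.
\]

\subsection{Factorization systems}
Consider a family of series $Z_{K/J}(\lambda)=1+O(\hbar)$, indexed by $J\subset K\subset I$, whose coefficients are polynomial functions $\h^*\to(U\g)^\h$. Assume that $Z_{K/K}=1$, and write $Z_K=Z_{K/\emptyset}$. We call the family a \emph{factorization system} if the following axioms hold.
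\begin{itemize}
\item[(Z1)] Let $B$ be a union of connected components of $K$ containing $K\setminus J$. Then $Z_{K/J}(\lambda)$ lies in $U\g_B\fml$ and depends only on $\{\lambda(h_j)\}_{j\in B}$.
\item[(Z2)] For $i\in J$ and $v\in V[\nu]$,
\begin{align*}
Z_{K/J}(\lambda)f_iv&=f_iZ_{K/J}(\lambda-\alpha_i)v&&\text{if }\lambda(h_i)=0,\\
Z_{K/J}(\lambda)e_iv&=e_iZ_{K/J}(\lambda)v&&\text{if }(\lambda+\nu)(h_i)=-2.
\end{align*}
\item[(Z3)] $Z_J(\lambda)Z_{K/J}(\lambda)Z_K(\lambda)^{-1}$ does not depend on $\lambda$.
\item[(Z4)] Let $\nu,\ell\in\Z_{\geqslant0}$, and consider the weight space $\nu$ of the simple $\g_{\{i\}}$--module of highest weight $\nu+2\ell$. Let $z_{\nu,\ell}(m)$ be the eigenvalue of $Z_{\{i\}}(\lambda)$ on it when $\lambda(h_i)=m$. Then
\[
\frac{z_{\nu,\ell}(m)}{z_{\nu,\ell}(-m-\nu-2)}
=\prod_{j=1}^{\ell}\frac{S_i(m+\nu+1+j)}{S_i(m+1-j)}.
\]
\end{itemize}
The last axiom is the counterpart of the condition on $G^+(x)G^+(-x)$ in \cite{AG}.

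\subsection{The Euler system}\label{ss:euler}
Let $\sh=\hbar/2\pi\iota$, where $\iota=\sqrt{-1}$. For $\alpha\in R$ and $k\geqslant1$, use \eqref{eq:b} to define the power series in $\hbar$
\[
b_{\alpha,k}(\lambda)=b_\alpha\Big((\lambda+\rho)(h_\alpha)+\frac{k}{d_\alpha\sh}\Big).
\]
Given $J\subset K$, let $|\alpha|_J$ be the sum of the coefficients of $\alpha$ at the simple roots outside $J$. Choose a convex order on $R_K$ which begins with $R_J$. Let $\Pi^N_{K/J}(\lambda)$ be the product of the $b_{\alpha,k}(\lambda)$ for $\alpha\in R_K\setminus R_J$ and $1\leqslant k\leqslant N|\alpha|_J$. The factors are arranged from right to left by increasing $k/|\alpha|_J$, and ties are broken by the convex order. Set
\begin{equation}\label{eq:euler}
Z_{K/J}(\lambda)=\lim_{N\to\infty}N^{-\sh C_{K/J}}\,\Pi^N_{K/J}(\lambda),
\qquad C_{K/J}=\sum_{\alpha\in R_K\setminus R_J}d_\alpha f_\alpha e_\alpha .
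\end{equation}
Each coefficient of $\hbar$ stays in a finite--dimensional space, and the limit is taken there.

\subsection{The associator system}\label{ss:assoc}
A Drinfeld associator \cite{D3} is the exponential $\Phi(a,b)$ of a Lie series without linear term, such that $\Phi(a,b)\Phi(b,a)=1$ and
\begin{gather}
e^{a/2}\Phi(c,a)e^{c/2}\Phi(b,c)e^{b/2}\Phi(a,b)=1\qquad\text{if }a+b+c=0,\label{eq:hex}\\
\Phi_{1,2,34}\Phi_{12,3,4}=\Phi_{2,3,4}\Phi_{1,23,4}\Phi_{1,2,3}.\label{eq:pent}
\end{gather}
Here $\Phi_{1,2,3}=\Phi(t_{12},t_{23})$, $\Phi_{12,3,4}=\Phi(t_{13}+t_{23},t_{34})$, and so on, where the $t_{ij}$ satisfy the infinitesimal braid relations. Associators with rational coefficients exist \cite{D3}.

Let $\pi_J:U\n^-\to U\n_J^-$ be the anti--homomorphism which sends $f_j$ to $-f_j$ for $j\in J$, and to $0$ otherwise. Define $\ev_{J,\lambda}:U\g\otimes U\g\to U\g$ by
\[
\ev_{J,\lambda}(n^-p\,n^+\otimes u)=\varepsilon(n^+)\,p(\lambda)\,\pi_J(n^-)\,u
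\qquad(n^\pm\in U\n^\pm,\ p\in U\h),
\]
where $\varepsilon$ is the counit. Set
\begin{equation}\label{eq:assoc}
Z_{K/J}(\lambda)=\ev_{J,\lambda}\Phi(\hbar X,\hbar X^{21}),\qquad
X=-\sum_{\alpha\in R_K\setminus R_J}d_\alpha(f_\alpha e_\alpha\otimes1+e_\alpha\otimes f_\alpha).
\end{equation}

\subsection{Isomorphism $\varphi$}\label{ss:main}
Fix a chain $\emptyset=J_0\subset J_1\subset\cdots\subset J_r=I$. The chain $\emptyset\subset I$ is allowed. Put
\[
\T(\lambda)=Z_{J_1/J_0}(\lambda)Z_{J_2/J_1}(\lambda)\cdots Z_{J_r/J_{r-1}}(\lambda),
\]
and expand $\T(z\alpha_i)e_i\T(z\alpha_i)^{-1}=\sum_{s\geqslant0}z^se_{i,s}$. Define $\varphi(h)=h$ for $h\in\h$, and
\begin{equation}\label{eq:phi}
\varphi(E_i)=\frac{d_i\hbar}{q_i-q_i^{-1}}\sum_{s\geqslant0}\Big(-\frac{h_i}{2}\Big)^se_{i,s},
\qquad
\varphi(F_i)=\T(0)\,f_i\,\T(-\alpha_i)^{-1}.
\end{equation}

\begin{thm}
Let $\g$ be any complex semisimple Lie algebra, and let $Z$ be given by \eqref{eq:euler} or by \eqref{eq:assoc}.
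\begin{enumerate}
\item The formulae \eqref{eq:phi} define an isomorphism of algebras $\varphi:\Uhg\to U\g\fml$, which is the identity on $\h$ and modulo $\hbar$.
\item $\varphi$ maps $U_\hbar\g_B$ onto $U\g_B\fml$ for $B=J_1,\dots,J_r$. If $r=|I|$, this also holds for every connected component $B$ of any $J_k$.
\item $\varphi$ has a semi--classical limit (see Section \ref{s:sc}).
\item If $Z$ is given by a rational associator, then $\varphi$ is defined over $\Q$.
\end{enumerate}
\end{thm}

\subsection{Remarks}
\begin{enumerate}
\item Parts (1) and (2) hold for every factorization system.
\item Every associator equals $1+\frac1{24}[a,b]$ up to terms of degree three. For \eqref{eq:assoc} and the chain $\emptyset\subset I$, this gives
\[
\T(\lambda)=1+\frac{\hbar^2}{24}\sum_{\alpha\in R}(\lambda,\alpha)\,d_\alpha f_\alpha e_\alpha+O(\hbar^3).
\]
\end{enumerate}

\subsection{The case of $\fsl_2$}\label{ss:sl2}
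Let $Z$ be a factorization system. Let $\mathsf E_i,\mathsf F_i\in U\g_{\{i\}}\fml$ be given by \eqref{eq:phi} with $Z_{\{i\}}$ in place of $\T$. We claim that
\begin{equation}\label{eq:sl2}
[\mathsf E_i,\mathsf F_i]=[h_i]_i .
\end{equation}
We drop the index $i$. On the weight space considered in (Z4), $fe$ acts by $\ell(\ell+\nu+1)$. For $\ell\geqslant1$, the operator $\mathsf F\mathsf E$ therefore acts by
\[
\frac{\ell(\ell+\nu+1)}{S(1)}\cdot
\frac{z_{\nu,\ell}(0)}{z_{\nu,\ell}(-\nu-2)}\cdot
\frac{z_{\nu+2,\ell-1}(-\nu-2)}{z_{\nu+2,\ell-1}(-2)}.
\]
Since $S$ is even and $S(0)=1$, (Z4) turns this into
\[
\frac{\ell(\ell+\nu+1)}{S(1)}
\prod_{j=1}^{\ell}\frac{S(\nu+1+j)}{S(j-1)}
\prod_{j=1}^{\ell-1}\frac{S(j+1)}{S(\nu+1+j)}
=[\ell][\ell+\nu+1].
\]
The result is also correct for $\ell=0$. For $\nu\geqslant2$, the scalar by which $\mathsf E\mathsf F$ acts on weight $\nu$ is the one by which $\mathsf F\mathsf E$ acts on weight $\nu-2$. Hence the commutator acts by
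\[
[\ell+1][\ell+\nu]-[\ell][\ell+\nu+1]=[\nu].
\]
The coefficients of both sides of \eqref{eq:sl2} are polynomials in $h$ and $fe$. They agree on a Zariski dense set, which proves the claim.

\subsection{Proof of Theorem \ref{ss:main}}\label{ss:proof}
By Propositions \ref{ss:eulerpf} and \ref{ss:assocpf}, both families are factorization systems. Part (3) is proved in Section \ref{s:sc}, and (4) can be read off from \eqref{eq:assoc}. We prove (1) and (2).

Repeated use of (Z3) gives, for each $i$,
\[
\T(\lambda)=u_iZ_{\{i\}}(\lambda)Z_{I/\{i\}}(\lambda),
\]
where $u_i$ has weight zero and is independent of $\lambda$. By (Z2) the last factor cancels in the expressions below, and by (Z1) the middle factor depends only on $\lambda(h_i)$. Thus
\begin{align}
\T(\lambda)f_i\T(\lambda-\alpha_i)^{-1}&=u_i\mathsf F_iu_i^{-1}
&&\text{if }\lambda(h_i)=0,\label{eq:wF}\\
S_i(1)^{-1}\T(\lambda)e_i\T(\lambda)^{-1}&=u_i\mathsf E_iu_i^{-1}
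&&\text{on $V[\nu]$, if }(\lambda+\nu)(h_i)=-2.\label{eq:wE}
\end{align}
Taking for $\lambda$ a multiple of $\alpha_i$, we see that the right--hand sides are $\varphi(F_i)$ and $\varphi(E_i)$. These have weights $-\alpha_i$ and $\alpha_i$, and by \eqref{eq:sl2} they satisfy \eqref{eq:EF} for $i=j$.

Let $i\neq j$. Given $\nu$, choose $\lambda$ with $\lambda(h_j)=0$ and $(\lambda-\alpha_j+\nu)(h_i)=-2$. Compute $\varphi(F_j)$ by \eqref{eq:wF} at $\lambda$. Compute $\varphi(E_i)$ by \eqref{eq:wE}, at $\lambda-\alpha_j$ on $V[\nu]$ and at $\lambda$ on $V[\nu-\alpha_j]$. On $V[\nu]$ we get
\[
[\varphi(E_i),\varphi(F_j)]=S_i(1)^{-1}\,\T(\lambda)\,[e_i,f_j]\,\T(\lambda-\alpha_j)^{-1}=0.
\]

The weight relations and \eqref{eq:EF} imply that each Serre expression in the $E$'s commutes with all $F_k$, and vice versa \cite[Ch.~4]{Ja}. Suppose that the image of a Serre expression is nonzero, and let $x$ be its lowest nonzero coefficient in $\hbar$. Let $V$ be a simple highest weight module.
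\begin{itemize}
\item In the case of the $E$'s, $x$ kills the highest weight vector and commutes with all $f_k$. Hence $xV=0$.
\item In the case of the $F$'s, $x$ lowers weights and commutes with all $e_k$. If $v$ has maximal weight among the weight vectors with $xv\neq0$, then $xv$ is a singular vector below the highest weight. This is impossible, so again $xV=0$.
\end{itemize}
Thus $x=0$, a contradiction. Hence $\varphi$ is a homomorphism. It is the identity modulo $\hbar$, its source is complete and separated, and its target is topologically free. It is therefore bijective.

For (2), let $i\in J_k$. By (Z2), the factors $Z_{J_l/J_{l-1}}$ with $l>k$ cancel in \eqref{eq:phi}. By (Z1), the other factors lie in $U\g_{J_k}\fml$. Suppose now that $r=|I|$, and let $B$ be the component of $J_k$ containing $i$. By (Z1), a factor with $l\leqslant k$ either lies in $U\g_B\fml$, or commutes with $\g_B$ and is constant along $\C\alpha_i$. Factors of the second kind cancel as well. In both cases $\varphi$ maps $U_\hbar\g_B$ into $U\g_B\fml$, and it is onto because it is so modulo $\hbar$.\qed

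\section{Verma modules and extremal projectors}\label{s:verma}

In this section, we explain the origin of (Z2) and relate the series $b_\alpha$ to Verma modules.

\subsection{Induction and coinvariants}\label{ss:ind}
Let $\fk$ be a reductive subalgebra with $\fl_J\subset\fk\subset\g$. We use the positive system of $\fk$ contained in $R$, with Weyl vector $\rho_\fk$, and write $\fk=\m^-\oplus\fl_J\oplus\m^+$. For an $\fl_J$--module $A$, put
\[
\Ind A=U\fk\otimes_{U(\fl_J+\m^+)}A.
\]
We denote coinvariants by a subscript. The inclusion $A\subset\Ind A$ induces identifications
\[
(\Ind A\otimes V)_{\m^-}=A\otimes V,\qquad
(M_J(\lambda)\otimes V)_{\n_J^-}=V,
\]
the second being a special case of the first. In the second one, the class of $nv_\lambda\otimes v$ is $\pi_J(n)v$. Let $\pr:\Ind A\to A$ be the projection along $\m^-\Ind A$.

\subsection{The two hyperplanes}\label{ss:wall}
\begin{lem}
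Let $\sigma_\lambda$ be $\fl_J$--linear endomorphisms of the modules $M_J(\lambda)\otimes V$, which commute with the homomorphisms between Verma modules. Then the induced endomorphisms of $(M_J(\lambda)\otimes V)_{\n_J^-}=V$ satisfy {\rm(Z2)}.
\end{lem}

\begin{proof}
If $\lambda(h_i)=0$, there is a homomorphism $M_J(\lambda-\alpha_i)\to M_J(\lambda)$ with $v_{\lambda-\alpha_i}\mapsto f_iv_\lambda$. It induces $-f_i$ on $V$, and this gives the first identity.

Let $(\lambda+\nu)(h_i)=-2$ and $N=M_J(\lambda)\otimes V$. The weight space $\lambda+\nu$ of $\n_J^-N$ is spanned by the vectors $f_jw$ with $j\in J$ and $w\in N[\lambda+\nu+\alpha_j]$. For these,
\[
e_if_jw=f_je_iw+\delta_{ij}h_iw=f_je_iw.
\]
So $e_i$ descends to the coinvariants of weight $\lambda+\nu$. The resulting map is $e_i:V[\nu]\to V[\nu+\alpha_i]$, and it commutes with the map induced by $\sigma_\lambda$.
\end{proof}

\subsection{From invariants to coinvariants}\label{ss:sigma}
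Let $A=M_J(\lambda)$. Call $\lambda$ \emph{good} if $\ker\pr$ contains no nonzero $\fk$--submodule. Choose $\mu$ orthogonal to $R_J$ and with positive inner product with all other positive roots. If $\lambda+s\mu$ is not good, then $\ker\pr$ contains a singular vector. The Casimir operator then gives $2(\lambda+s\mu+\rho_\fk,\beta)=(\beta,\beta)$ for some $\beta$ in the root lattice with $(\mu,\beta)>0$. Hence every line $\lambda+\C\mu$ is good outside a countable set.

For good $\lambda$, the Shapovalov map $w\mapsto(u\mapsto\pr(uw))$ from $\Ind A$ to the graded space $\operatorname{Hom}(U\m^+,A)$ is injective. It is then bijective, by comparison of weight multiplicities. It follows that $\pr\otimes1$ maps $(\Ind A\otimes V)^{\m^+}$ bijectively onto $A\otimes V$. The composition
\[
A\otimes V\xleftarrow{\ \sim\ }(\Ind A\otimes V)^{\m^+}\longrightarrow(\Ind A\otimes V)_{\m^-}=A\otimes V
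\]
is $\fl_J$--linear and natural in $A$. Let $\sigma_{\fk/J}(\lambda)$ be the induced endomorphism of $V$. By Cramer's rule, it is a rational function of $\lambda$ which is regular at good points. By Lemma \ref{ss:wall}, it satisfies (Z2) on a Zariski dense subset of each of the two hyperplanes, and hence as an identity of rational functions on them.

\subsection{Product formula}\label{ss:prod}
On the weight space $\nu$ of the simple $\fsl_2$--module of highest weight $\nu+2\ell$, the element $f^me^m$ acts by $\prod_{j=1}^m(\ell+1-j)(\ell+\nu+j)$. The Chu--Vandermonde identity gives, on this space,
\begin{equation}\label{eq:chu}
b(t)=\prod_{j=1}^\ell\frac{t+\nu+j}{t-j},\qquad
b(t)^{-1}=\sum_{m\geqslant0}\frac{(-1)^m}{m!}f^me^m\prod_{j=1}^m\frac1{h+t+j}.
\end{equation}
Let $p_\gamma(t)$ be the second series, written for the root $\gamma$.

Let $\gamma_1<\dots<\gamma_n$ be a convex order on the positive roots of $\fk$. We use the theorem of Asherova, Smirnov and Tolstoy (\cite{AST}, \cite[\S4]{To}): the product
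\[
P=p_{\gamma_1}(\rho_\fk(h_{\gamma_1}))\cdots p_{\gamma_n}(\rho_\fk(h_{\gamma_n}))
\]
satisfies $e_\gamma P=Pf_\gamma=0$ for every positive root $\gamma$ of $\fk$. The case $J=\emptyset$ of the next result is known \cite{EV,Kh}. We include a proof to fix conventions.

\begin{prop}
Suppose that $R_J=\{\gamma_1,\dots,\gamma_l\}$, and put $x=\lambda+\rho_\fk$. Then
\[
\sigma_{\fk/J}(\lambda)=b_{\gamma_n}(x(h_{\gamma_n}))\cdots b_{\gamma_{l+1}}(x(h_{\gamma_{l+1}})).
\]
In particular, the product is independent of the convex order.
\end{prop}

\begin{proof}
We may assume that no $\lambda(h_\gamma)$ is an integer. Let first $J=\emptyset$, and let $M$ be the Verma module of $\fk$ with highest weight $\lambda$. The vector $P(v_\lambda\otimes v)\in M\otimes V$ is singular, and its class in the coinvariants is $v$. Its coefficient of $v_\lambda$ is therefore $\sigma_{\fk/\emptyset}(\lambda)^{-1}v$.

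Let $\mathfrak u_j$ be spanned by $f_{\gamma_{j+1}},\dots,f_{\gamma_n}$, and put $M_j=\mathfrak u_jU(\mathfrak u_j)v_\lambda$. Together with $e_{\gamma_1},\dots,e_{\gamma_j}$, the algebra $\mathfrak u_j$ spans the nilradical $\n_j'$ of a Borel subalgebra. By the PBW theorem, $U(\n_j')v_\lambda=\C v_\lambda\oplus M_j$. Since $\n'_jU(\n_j')v_\lambda$ does not contain the weight $\lambda$, we have $e_{\gamma_j}M_j\subset M_j$. Consequently, the $j$th factor of $P$ maps
\[
v_\lambda\otimes w+M_j\otimes V\quad\text{into}\quad
v_\lambda\otimes p_{\gamma_j}(x(h_{\gamma_j}))w+M_{j-1}\otimes V.
\]
Applying this for $j=n,\dots,1$, and using $p_\gamma=b_\gamma^{-1}$, we obtain the formula.

For general $J$, the map $\pr\otimes1$ sends $\fk$--singular vectors to $\fl_J$--singular vectors with the same coefficient of $v_\lambda$. Hence $\sigma_{\fk/\emptyset}=\sigma_{\fk/J}\,\sigma_{\fl_J/\emptyset}$. The formula follows from the first case, since $\rho_\fk$ and $\rho_{\fl_J}$ agree on the coroots of $\g_J$.
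\end{proof}

\section{The Euler system}\label{s:euler}

In this section, we prove that \eqref{eq:euler} converges and satisfies the axioms.

\subsection{Galleries}\label{ss:gal}
Fix $K$, and consider the alcoves in $\h^*_{\mathbb R}$ cut out by the hyperplanes $(\alpha,\xi)=k$, for $\alpha\in R_K$ and $k\in\Z$. Let $\fk_\xi\supset\h$ be the reductive subalgebra whose positive roots are the $\alpha\in R_K$ with $(\alpha,\xi)\in\Z$. For every hyperplane through $\xi$ with $k\geqslant1$,
\begin{equation}\label{eq:xi}
b_{\alpha,k}(\lambda)=b_\alpha(x(h_\alpha)),\qquad x=\lambda+\rho+\xi/\sh.
\end{equation}

Take a minimal gallery from the fundamental alcove to a dominant one. It crosses only hyperplanes with $k\geqslant1$, each in the positive direction. Multiply the corresponding $b_{\alpha,k}(\lambda)$ from right to left. \emph{The result depends only on the last alcove.} Indeed, two such galleries are related by braid moves. A braid move takes place around a face of codimension two. It exchanges the two convex orders for $\fk_\xi$, where $\xi$ is a generic point of this face. By \eqref{eq:xi} and Proposition \ref{ss:prod}, it does not change the product.

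Let $J\subset K$. Choose $\mu',\mu$ such that $(\alpha,\mu')=|\alpha|_J$ and $(\alpha,\mu)=\hgt\alpha$ for $\alpha\in R_K$, and put $\mu''=\mu-\mu'$. Let $\mathcal A(\xi)$ be the alcove containing $\xi+\epsilon\mu$ for small $\epsilon>0$.

Group the factors of $\Pi^N_{K/J}$ according to $s=k/|\alpha|_J$. The group of $s$ is indexed by the positive roots of $\fk_{s\mu'}$ outside $R_J$, in convex order. It corresponds to a minimal gallery around $s\mu'$, leading to $\mathcal A(s\mu')$ from $\mathcal A(s'\mu')$, where $s'$ is slightly smaller than $s$. Hence $\Pi^N_{K/J}$ is the product attached to $\mathcal A(N\mu')$. Moreover, by Proposition \ref{ss:prod}, the group of $s$ equals
\begin{equation}\label{eq:block}
\sigma_{\fk/J}(\lambda+\rho-\rho_\fk+s\mu'/\sh),\qquad\fk=\fk_{s\mu'}.
\end{equation}

\subsection{Verification of the axioms}\label{ss:eulerpf}
\begin{prop}
The limits \eqref{eq:euler} exist and form a factorization system.
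\end{prop}

\begin{proof}
All estimates concern a fixed coefficient of $\hbar$, on which the constant $c$ may depend. The series $b_{\alpha,k}$ is obtained from $b_{\alpha,1}$ by replacing $\hbar$ with $\hbar/k$. Thus
\begin{equation}\label{eq:est}
b_{\alpha,k}(\lambda)=1+\frac{\sh}{k}\,d_\alpha f_\alpha e_\alpha+O(k^{-2}).
\end{equation}
In particular, any product of distinct factors with $k=O(N)$ is $O(\log^cN)$. We write $\approx$ for equality up to $O(N^{-1/2}\log^cN)$.

\emph{Convergence.} In passing from $N$ to $N+1$, the root $\alpha$ contributes $|\alpha|_J$ new factors, each with $k=N|\alpha|_J+O(1)$. Therefore
\[
\Pi^{N+1}_{K/J}=\big(1+\sh C_{K/J}/N+O(N^{-2})\big)\Pi^N_{K/J}.
\]
Consecutive terms in \eqref{eq:euler} thus differ by $O(N^{-2}\log^cN)$. So the limit exists, and $\Pi^N_{K/J}\approx N^{\sh C_{K/J}}Z_{K/J}$.

\emph{Axioms} (Z1) \emph{and} (Z2). The first holds because $R_K\setminus R_J\subset R_B$. The shift of $\lambda$ in \eqref{eq:block} vanishes on $h_i$ for $i\in J$, so each group of factors satisfies (Z2) by \S\ref{ss:sigma}. So does $N^{-\sh C_{K/J}}$, because $C_{K/J}$ commutes with $\fl_J$. Finally, (Z2) is preserved by products and limits.

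\emph{Axiom} (Z3). Let $L=\lfloor\sqrt N\rfloor$. There is a minimal gallery to $\mathcal A(N\mu)$ which passes through $\mathcal A(N\mu')$ and $\mathcal A(N\mu'+L\mu'')$. It gives a factorization
\[
\Pi^N_{K/\emptyset}(\lambda)=Y''(\lambda)\,Y'(\lambda)\,\Pi^N_{K/J}(\lambda).
\]
By \S\ref{ss:gal} for $\g_J$, the factors of $Y'$ with $\alpha\in R_J$ multiply to $\Pi^L_{J/\emptyset}$. There are $O(L)$ other factors, all with $k>N$. Hence $Y'\approx\Pi^L_{J/\emptyset}$. The convergence estimate above gives $\Pi^L_{J/\emptyset}=L^{\sh C_{J/\emptyset}}Z_J+O(L^{-1}\log^cL)$. All factors of $Y''$ have $k>L$, and the first two terms of \eqref{eq:est} do not involve $\lambda$. Hence $Y''(\lambda)\approx Y''(0)$. Since $C_{K/J}$ commutes with $Z_J$, we obtain
\[
Z_K(\lambda)Z_{K/J}(\lambda)^{-1}Z_J(\lambda)^{-1}\approx
N^{-\sh C_{K/\emptyset}}\,Y''(0)\,L^{\sh C_{J/\emptyset}}N^{\sh C_{K/J}}.
\]
The left--hand side is thus a limit of elements independent of $\lambda$.

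\emph{Axiom} (Z4). Put $G(z)=1/\Gamma(1+d_i\sh z)$, and recall that
\[
\frac{1}{\Gamma(1+z)}=\lim_{N\to\infty}N^{-z}\prod_{k=1}^N\Big(1+\frac zk\Big).
\]
By \eqref{eq:chu} and the identity $\sum_{j=1}^\ell(\nu+2j)=\ell(\ell+\nu+1)$, we have
\[
z_{\nu,\ell}(m)=\prod_{j=1}^\ell\frac{G(m+\nu+1+j)}{G(m+1-j)}.
\]
The axiom follows from the reflection formula $G(z)G(-z)=S_i(z)$.
\end{proof}

\section{The associator system}\label{s:ass}

In this section, we verify the axioms for \eqref{eq:assoc}. The pentagon gives (Z3), and together with the hexagon it gives (Z4).

\subsection{The operators $\Theta$}\label{ss:theta}
We use \S\ref{ss:ind} with $\fk=\fl_K$, and allow $V$ to be an $\fl_K$--module. Let $\Omega^K$ be the Casimir tensor of $\fl_K$, and put $\Phi^K=\Phi(\hbar\Omega^K_{12},\hbar\Omega^K_{23})$. This operator is $\fl_K$--linear and natural in its three arguments. Every term of $\Omega^K-\Omega^J$ has one leg in $\m^+$ and one in $\m^-$. Consequently:
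\begin{itemize}
\item[(a)] $\Omega^K$ restricts to $\Omega^J$ on $A\otimes B\subset\Ind A\otimes\Ind B$;
\item[(b)] the projection $N\otimes N'\to N_{\m^-}\otimes N'_{\m^-}$ intertwines $\Omega^K$ and $\Omega^J$.
\end{itemize}
For $\fl_J$--modules $A,B$, define an endomorphism $\Theta_{A,B}$ of $(A\otimes B\otimes V)\fml$ as follows. Include into $\Ind A\otimes\Ind B\otimes V$, apply $\Phi^K$, and project onto
\[
(\Ind A)_{\m^-}\otimes(\Ind B\otimes V)_{\m^-}=A\otimes B\otimes V.
\]
Then $\Theta_{A,B}$ is $\fl_J$--linear and natural in $A$ and $B$.

Take for $B$ the trivial module $\C$. Identify $(\Ind A\otimes\Ind\C\otimes V)_{\m^-}$ with $\Ind A\otimes V$ through the vectors $w\otimes1\otimes v$. In this space,
\[
\Omega^K_{12}(w\otimes1\otimes v)=\sum_{\alpha\in R_K\setminus R_J}d_\alpha\,e_\alpha w\otimes f_\alpha1\otimes v=X(w\otimes v).
\]
Similarly, $\Omega^K_{23}$ acts as $X^{21}$. Hence $\Theta_{A,\C}=(\pr\otimes1)\Phi(\hbar X,\hbar X^{21})$ on $A\otimes V$. For $A=M_J(\lambda)$, this shows that \emph{$\Theta_{A,\C}$ induces the operator \eqref{eq:assoc} on $(A\otimes V)_{\n_J^-}=V$.}

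\subsection{The pentagon}\label{ss:pent}
Let $T_K(\eta,\lambda)$ be the operator $\Theta_{A,B}$ for the pair $\emptyset\subset K$, where $A,B$ are the characters $\eta,\lambda$ of $\h$. It acts on $V\fml$, and $T_K(\eta,0)=Z_K(\eta)$.

\begin{lem}
$T_J(\eta,\lambda)\,Z_{K/J}(\eta+\lambda)=Z_{K/J}(\lambda)\,T_K(\eta,\lambda)$.
\end{lem}

\begin{proof}
Apply \eqref{eq:pent} to the subspace $A\otimes B\otimes\C\otimes V$ of $\Ind A\otimes\Ind B\otimes\Ind\C\otimes V$, and project onto
\[
(\Ind A)_{\m^-}\otimes(\Ind B)_{\m^-}\otimes(\Ind\C\otimes V)_{\m^-}.
\]
On the left--hand side, $\Phi_{1,2,34}$ becomes $\Phi^J$ by (b). The factor $\Phi_{12,3,4}$ gives $\Theta_{A\otimes B,\C}$, by naturality for the map $\Ind(A\otimes B)\to\Ind A\otimes\Ind B$.

On the right--hand side, $\Phi_{1,2,3}$ acts as $1$ by (a). By naturality for $\Ind B\to\Ind B\otimes\Ind\C$, we may compute $\Phi_{1,23,4}$ in $\Ind A\otimes\Ind B\otimes V$. The remaining map on the last two factors is
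\[
\Ind B\otimes V\to\Ind B\otimes\Ind\C\otimes V
\xrightarrow{\Phi^K}\Ind B\otimes\Ind\C\otimes V\to B\otimes V.
\]
It factors through the $\m^-$--coinvariants, where it equals $\Theta_{B,\C}$. We have shown that
\[
\Phi^J\,\Theta_{A\otimes B,\C}=(1\otimes\Theta_{B,\C})\,\Theta_{A,B}.
\]

Now take $A=M_J(\eta)$ and $B=M_J(\lambda)$. Apply this identity to $v_\eta\otimes v_\lambda\otimes v$, and project onto $A_{\n_J^-}\otimes(B\otimes V)_{\n_J^-}$. The left--hand side gives $T_J(\eta,\lambda)Z_{K/J}(\eta+\lambda)v$, by naturality for $M_J(\eta+\lambda)\to A\otimes B$. The right--hand side gives $Z_{K/J}(\lambda)T_K(\eta,\lambda)v$, by transitivity of induction and of coinvariants.
\end{proof}

\subsection{Verification of the axioms}\label{ss:assocpf}
\begin{prop}
The series \eqref{eq:assoc} form a factorization system.
\end{prop}

\begin{proof}
Axiom (Z1) holds because $X\in U\g_B\otimes U\g_B$. Axiom (Z2) follows from \S\ref{ss:theta} and Lemma \ref{ss:wall}. Lemma \ref{ss:pent} with $\lambda=0$ reads $Z_J(\eta)Z_{K/J}(\eta)=Z_{K/J}(0)Z_K(\eta)$, which is (Z3).

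It remains to prove (Z4). Adding scalars to the arguments of $\Phi$ does not change it. After rescaling $\hbar$, we may therefore assume that $\g=\fsl_2$ and $d_i=1$, and we drop the index $i$. Let $V$ be simple of highest weight $\nu+2\ell$, and let $v$ span $V[\nu]$. Put
\[
x=\lambda+1,\qquad y=x+\nu+1,\qquad\kappa=\ell(\ell+\nu+1).
\]
Let $t(x,y)$ be the eigenvalue of $T_I(1,\lambda)$ on $v$. Lemma \ref{ss:pent} with $J=\emptyset$ gives
\begin{equation}\label{eq:rec}
z_{\nu,\ell}(x)=z_{\nu,\ell}(x-1)\,t(x,y).
\end{equation}

By naturality, in computing $t$ we may replace $M(1)$ with its quotient $\C^2$. We may also work in the weight space $\lambda+\nu+1$ of $(\C^2\otimes M(\lambda)\otimes V)_{\n^-}$. If $\ell=0$, this space is a line, so $t=1$ and (Z4) follows. Otherwise, it has the basis $v_1\otimes v_\lambda\otimes v$, $fv_1\otimes v_\lambda\otimes ev$. Identify the coinvariants with $\C^2\otimes V$. Then $\Omega_{12}=X+\frac\lambda2h\otimes1$ and $\Omega_{23}=X^{21}+\frac\lambda2\,1\otimes h$. Up to scalars, their matrices are
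\[
a=\begin{pmatrix}x/2&-\kappa\\0&-x/2\end{pmatrix},\qquad
b=\begin{pmatrix}-y/2&0\\-1&y/2\end{pmatrix}.
\]
The number $t(x,y)$ is the upper left entry of $g=\Phi(\hbar a,\hbar b)$. We claim that
\begin{equation}\label{eq:refl}
t(x,y)\,t(-y,-x)=\frac{S(y+\ell)\,S(x-\ell)}{S(y)\,S(x)}.
\end{equation}

We may take $x$ generic. Consider the rank one idempotents $P=\frac12+a/x$ and $Q=\frac12-b/y$. The second row of $P$ and the second column of $Q$ vanish, so
\[
t(x,y)=\tr(QgP)/\tr(QP).
\]
Traces of words in $a,b$ are polynomials in $\tr a^2$, $\tr b^2$ and $\tr ab=\kappa-xy/2$. Inside a trace, the substitution $(x,y)\mapsto(-y,-x)$ therefore exchanges $a$ with $b$, $P$ with $Q$, and $g$ with $g^{-1}$. Thus $t(-y,-x)=\tr(Pg^{-1}Q)/\tr(QP)$, and
\[
t(x,y)\,t(-y,-x)=\theta/\tr(QP),\qquad\text{where }\theta=\tr(QgPg^{-1}).
\]

The hexagon \eqref{eq:hex} and its image under $a\leftrightarrow b$ give the formal identity
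\[
e^{-a/2}\Phi(b,a)e^{-b}\Phi(a,b)e^{-a/2}=\Phi(c,a)e^{c}\Phi(a,c).
\]
Hence $\tr(e^{-\hbar b}ge^{-\hbar a}g^{-1})=\tr e^{-\hbar(a+b)}$. The eigenvalues of $a+b$ are $\pm n/2$, with $n=\nu+2\ell+1$. Expanding the exponentials in the idempotents, we find
\[
\theta\,(q^{x-y}+q^{y-x})+(1-\theta)(q^{x+y}+q^{-x-y})=q^n+q^{-n}.
\]
Therefore $\theta=[y+\ell][x-\ell]/([x][y])$. Since $\tr(QP)$ is the value of $\theta$ at $\hbar=0$, this proves \eqref{eq:refl}.

Let $m\in\Z_{\geqslant0}$. By \eqref{eq:rec}, the left--hand side of (Z4) is the product of the $t(x,y)$ for $-m\leqslant y\leqslant m+\nu+1$. The involution $(x,y)\mapsto(-y,-x)$ permutes these factors. By \eqref{eq:refl}, the product has the same square as
\[
\prod_{y=-m}^{m+\nu+1}\frac{S(y+\ell)}{S(y)}=\prod_{j=1}^\ell\frac{S(m+\nu+1+j)}{S(m+1-j)}.
\]
Both are $1$ modulo $\hbar$, so they are equal. Their coefficients are polynomials in $m$, and (Z4) follows for all $m$.
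\end{proof}

\section{The semi--classical limit}\label{s:sc}

In this section, we prove part (3) of Theorem \ref{ss:main}.

\subsection{Quantum duality}\label{ss:qd}
Let $H$ be a quantized enveloping algebra. Put $p_n=(\mathrm{id}-\varepsilon)^{\otimes n}\Delta^{(n)}$ and
\[
H'=\{x\in H: p_n(x)\in\hbar^nH^{\otimes n}\text{ for all }n\geqslant1\}.
\]
This is a closed subalgebra with $[H',H']\subset\hbar H'$ \cite{D1,Ga}. Part (3) is the assertion that $\varphi((\Uhg)')=(U\g\fml)'$.

For a Lie algebra $\mathfrak a$, the kernel of $p_n$ on $U\mathfrak a$ is the term $U_{\leqslant n-1}\mathfrak a$ of the PBW filtration. Hence $(U\mathfrak a\fml)'=\prod_n\hbar^nU_{\leqslant n}\mathfrak a$. We shall use the Lie algebra
\[
\fL(\mathfrak a)=\prod_n\hbar^nU_{\leqslant n+1}\mathfrak a=\{x:p_n(x)=O(\hbar^{n-1})\text{ for all }n\}.
\]
As for twists in \cite{EH}, we call $g=1+O(\hbar)$ \emph{admissible} if $\log g\in\fL(\mathfrak a)$. By the Campbell--Hausdorff formula, admissible elements form a group.

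\subsection{Coalgebra maps}\label{ss:coalg}
\begin{lem}
A coalgebra map $U\mathfrak a\to U\mathfrak b$ with $1\mapsto1$ sends admissible elements of counit $1$ to admissible elements.
\end{lem}

\begin{proof}
For $\varepsilon(g)=1$, define the cumulants $c_n(g)$ recursively by $\Delta^{(n)}(g)=\sum_\pi c_\pi(g)$. Here $\pi$ runs over the set partitions of $\{1,\dots,n\}$, and $c_\pi$ is the tensor product of the cumulants placed in the blocks of $\pi$. Call $g$ \emph{tame} if $c_n(g)=O(\hbar^{n-1})$ for all $n$. Coalgebra maps preserve tameness. It thus suffices to show, for $x=O(\hbar)$ with $\varepsilon(x)=0$, that $e^x$ is tame if and only if $x\in\fL(\mathfrak a)$.

Expand $\Delta^{(n)}(g)\Delta^{(n)}(g')$ and group the terms according to the join $\pi\vee\pi'$. As in \cite{LS}, this shows that $c_n(gg')$ is the sum of the $c_\pi(g)c_{\pi'}(g')$ for which $\pi\vee\pi'$ has a single block. Such a pair defines a connected bipartite graph with $|\pi|+|\pi'|$ vertices and $n$ edges. Hence $(n-|\pi|)+(n-|\pi'|)\geqslant n-1$. So products of tame elements are tame, over any commutative algebra of scalars.

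If $\tau^2=0$, then $c_n(1+\tau x)=\tau p_n(x)$ for $n\geqslant2$. So $1+\tau x$ is tame if and only if $x\in\fL(\mathfrak a)$. Note also that the coefficients of $c_n(e^{tx})$ are polynomials in $t$.

If $e^x$ is tame, then so is $e^{tx}$ for all $t\in\Z_{>0}$, and hence for indeterminate $t$. Reducing modulo $t^2$, we get $x\in\fL(\mathfrak a)$. Conversely, let $x\in\fL(\mathfrak a)$ and $t=\tau_1+\dots+\tau_N$ with $\tau_k^2=0$. Then $e^{tx}=\prod_k(1+\tau_kx)$ is tame. So $e^{tx}$ is tame over $\C[t]/(t^{N+1})$ for every $N$, and hence for $t=1$.
\end{proof}

\subsection{Proof of Theorem \ref{ss:main} (3)}
Identify polynomial functions $\h^*\to U\g$ with $U(\g\oplus\h)$. We first check that every $Z_{K/J}$ is admissible.

For \eqref{eq:assoc}, the elements $\hbar X$ and $\hbar X^{21}$ lie in $\fL(\g\oplus\g)$, so $\Phi(\hbar X,\hbar X^{21})$ is admissible. With $\lambda$ regarded as a variable, $\ev_{J,\lambda}$ is a coalgebra map $U(\g\oplus\g)\to U(\g\oplus\h)$. Hence Lemma \ref{ss:coalg} applies.

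For \eqref{eq:euler}, put $x=(\lambda+\rho)(h_\alpha)$. By \eqref{eq:chu}, the coefficient of $\hbar^n$ in $\log b_{\alpha,k}$ acts by a multiple of
\[
\sum_{j=1}^\ell\big((x+\nu+j)^n-(x-j)^n\big).
\]
This polynomial has degree at most $n+1$ in $x,\nu,\ell$. Under $h\mapsto\nu$ and $fe\mapsto\ell(\ell+\nu+1)$, the PBW filtration of $\C[h,fe]$ is the filtration by degree. So $b_{\alpha,k}$ is admissible. The same is true of $N^{-\sh C_{K/J}}$, and hence of the limit.

It follows that $s=\log\T$ lies in $\fL(\g\oplus\h)$, and so does $\T e_i\T^{-1}=e^{\operatorname{ad}s}e_i$. The substitution in \eqref{eq:phi} respects the filtration, so $\varphi(E_i)\in\fL(\g)$. Next, $\varphi(F_i)=e^D(f_i)$, where
\[
D(x)=[s(0),x]+x\,\big(s(0)-s(-\alpha_i)\big).
\]
Only terms of positive degree in $\lambda$ contribute to $s(0)-s(-\alpha_i)$, which therefore lies in $(U\g\fml)'$. Hence $D$ preserves $\fL(\g)$, and $\varphi(F_i)\in\fL(\g)$.

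The set $\{x:\hbar x\in(\Uhg)'\}$ is a Lie algebra, and the formulae for the coproduct show that it contains $\h$, $E_i$ and $F_i$. Taking iterated commutators, we find lifts $x_a\in\Uhg$ of a basis of $\g$ such that $\hbar x_a\in(\Uhg)'$ and $\hbar\varphi(x_a)\in(U\g\fml)'$.

Now let $H$ be either of the two Hopf algebras, and let $y_a$ be lifts of a basis of $\g$ with $\hbar y_a\in H'$. We claim that $H'$ consists of the series $\sum_n\hbar^nP_n(y)$, where $P_n$ is an ordered polynomial of degree at most $n$. Such series clearly lie in $H'$. Conversely, if $\hbar^nu\in H'$, then $p_{n+1}(u)=O(\hbar)$. So $u$ lies in $U_{\leqslant n}\g$ modulo $\hbar$, and we can subtract a suitable $\hbar^nP_n(y)$ and repeat. Applying the claim to the $x_a$ and to the $\varphi(x_a)$ completes the proof.\qed

\section{Nested families and Kac--Moody algebras}\label{s:compl}

In this section, we show that Theorem \ref{ss:main} (2) is optimal, and we remove the assumption that $\g$ is finite--dimensional.

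\subsection{Nested families}\label{ss:nested}
A family $\mathcal N$ of connected subdiagrams of $I$ is \emph{nested} if any two members are either comparable under inclusion, or disjoint and not joined by an edge.

\begin{prop}
There is an isomorphism $\Uhg\to U\g\fml$ which is the identity on $\h$ and modulo $\hbar$, and which maps $U_\hbar\g_B$ into $U\fl_B\fml$ for all $B\in\mathcal N$, if and only if $\mathcal N$ is nested. In that case, \eqref{eq:phi} provides one.
\end{prop}

\begin{proof}
Let $\mathcal N$ be nested. Order the vertices by the size of the smallest member of $\mathcal N$ containing them, and put last those contained in no member. Every $B\in\mathcal N$ is then a connected component of an initial segment, so Theorem \ref{ss:main} (2) applies.

Conversely, suppose that $B,B'\in\mathcal N$ violate the condition, and put $C=B\cap B'$ and $D=B\cup B'$. An isomorphism as in the statement has the same property for $C$ and $D$. Use it to make $\Uhg$ act on the adjoint representation $\g\fml$. Put $t_i=F_i\cdot e_i\in\h\fml$, and write $E_j\cdot t=\phi_j(t)e_j$ for $t\in\h\fml$. Let $c_{ji}=\phi_j(t_i)$, and let $\delta_J$ be the principal minor of $(c_{ji})$ indexed by $J$.

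For $J\in\{B,B',C,D\}$, the $t_i$ with $i\in J$ form a basis of the $\C\fml$--span of $\{h_i\}_{i\in J}$. Likewise, the $\phi_j$ with $j\in J$ form a basis of the span of $\{\alpha_j\}_{j\in J}$. The changes of basis are thus block triangular, and their determinants cancel in
\[
\chi=\frac{\delta_C\,\delta_D}{\delta_B\,\delta_{B'}}.
\]
Hence $\chi$ does not depend on $\hbar$.

On the other hand, \eqref{eq:EF} gives $c_{ii}=[2]_i$, and $c_{ji}=0$ if $a_{ij}=0$. Label an edge so that $a_{ij}=-1$. Neither $2\alpha_i+\alpha_j$ nor $\alpha_i-\alpha_j$ is a root, so
\[
c_{ij}c_{ji}\,e_i=E_iF_jE_jF_i\cdot e_i=F_jE_iF_iE_j\cdot e_i=F_jE_j\cdot e_i=[-a_{ji}]_j\,e_i.
\]
This scalar has degree $d_i-d_j<d_i+d_j$ in $q$. Since the diagram is a forest, $\delta_J$ is a Laurent polynomial in $q$ with leading term $\prod_{i\in J}q_i$. Thus $\chi\to1$ as $q\to\infty$, and so $\chi=1$.

Now set $q=1$, and project the simple roots orthogonally to the span of $\{\alpha_k\}_{k\in C}$. Then $\chi$ is the Gram determinant of the projections indexed by $D\setminus C$, divided by those indexed by $B\setminus C$ and by $B'\setminus C$. By the equality case of Fischer's inequality, the last two sets of projections are orthogonal to each other.

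Choose $i\in B\setminus C$ and $j\in B'\setminus C$, adjacent to each other if $C=\emptyset$, and both adjacent to $C$ otherwise. The inner product of their projections is
\[
(\alpha_i,\alpha_j)-\sum_{k,l\in C}(\alpha_i,\alpha_k)\,(G^{-1})_{kl}\,(\alpha_l,\alpha_j),
\]
where $G$ is the Gram matrix of $C$. If $C$ is nonempty, it is connected, so $G^{-1}$ has positive entries. In both cases the inner product is negative, a contradiction.
\end{proof}

\subsection{Kac--Moody algebras}\label{ss:KM}
Let $\g$ be a symmetrizable Kac--Moody algebra \cite{Kac}. For $\gamma$ in the root lattice, put
\[
\widehat U[\gamma]=\prod_{\beta\geqslant0}U\n^-[\gamma-\beta]\otimes U\h\otimes U\n^+[\beta].
\]
The algebra $\widehat U=\bigoplus_\gamma\widehat U[\gamma]$ acts on the modules of category $\mathcal O$. Define $\widehat U_\hbar[\gamma]$ in the same way from the triangular decomposition of $\Uhg$. In \eqref{eq:assoc}, replace $d_\alpha e_\alpha\otimes f_\alpha$ with the canonical element of $\g_\alpha\otimes\g_{-\alpha}$, and $d_\alpha f_\alpha e_\alpha$ with the corresponding sum of products.

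\begin{thm}
The formulae \eqref{eq:assoc} and \eqref{eq:phi} define a homomorphism $\varphi:\Uhg\to\widehat U\fml$, which is the identity on $\h$ and modulo $\hbar$. For every $\gamma$, it extends to a bijection $\widehat U_\hbar[\gamma]\to\widehat U[\gamma]\fml$.
\end{thm}

\begin{proof}
Let $V$ be a module in which every vector is killed by $U\n^+[\beta]$ for almost all $\beta$. All sums in \S\S\ref{ss:theta}--\ref{ss:pent} are then finite on each vector. Take for $V$ the quotient of $U\g$ by the left ideal generated by the $U\n^+[\beta]$ with $\hgt\beta>N$, and let $N$ grow. This shows that $Z_{K/J}(\lambda)$ lies in $\widehat U[0]\fml$, with components polynomial in $\lambda$. Lemmas \ref{ss:wall} and \ref{ss:pent} hold for $V$ in category $\mathcal O$ with the same proofs, and (Z4) only involves $\fsl_2$. So the four axioms hold, with $V$ in category $\mathcal O$.

Simple highest weight modules separate the elements of $\widehat U[\gamma]$. Indeed, let $u\neq0$, and let $\beta$ be minimal such that the component $u_\beta$ is nonzero. Only $u_\beta$ acts on the weight space $\lambda-\beta$ of the simple module of highest weight $\lambda$. It acts nontrivially for generic $\lambda$, because the Shapovalov form is then nondegenerate on the source and on the target.

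The argument of \S\ref{ss:proof} now shows that $\varphi$ is a homomorphism. The choice of $\lambda$ made there for $i\neq j$ is possible because the $h_i$ are linearly independent.

An element of $\widehat U$ of weight $\beta\geqslant0$ has only components indexed by $\beta'\geqslant\beta$, and such components span a left ideal. Hence $\varphi$ extends to $\widehat U_\hbar[\gamma]$. By the Gabber--Kac theorem \cite[Thm.~9.11]{Kac}, the Serre relations present $U\n^\pm$, so the extension reduces modulo $\hbar$ to the identity of $\widehat U[\gamma]$. Its source is complete and separated, and its target is topologically free. It is therefore bijective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A.~Appel and S.~Gautam, \emph{An explicit isomorphism between quantum and classical $\fsl_n$}, arXiv:1712.03601.

\bibitem{ATL} A.~Appel and V.~Toledano Laredo, \emph{A 2--categorical extension of Etingof--Kazhdan quantisation}, Selecta Math. (N.S.) \textbf{24} (2018).

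\bibitem{AST} R.~M. Asherova, Yu.~F. Smirnov and V.~N. Tolstoy, \emph{Description of a class of projection operators for semisimple complex Lie algebras}, Mat. Zametki \textbf{26} (1979).

\bibitem{D1} V.~G. Drinfeld, \emph{Quantum groups}, Proceedings of the I.C.M., Berkeley (1986), 798--820.

\bibitem{D2} V.~G. Drinfeld, \emph{On almost cocommutative Hopf algebras}, Leningrad Math. J. \textbf{1} (1990), 321--342.

\bibitem{D3} V.~G. Drinfeld, \emph{On quasitriangular quasi--Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline\Q/\Q)$}, Leningrad Math. J. \textbf{2} (1991), 829--860.

\bibitem{EH} B.~Enriquez and G.~Halbout, \emph{Poisson algebras associated to quasi--Hopf algebras}, Adv. Math. \textbf{186} (2004).

\bibitem{EK} P.~Etingof and D.~Kazhdan, \emph{Quantization of Lie bialgebras, part VI: quantization of generalized Kac--Moody algebras}, Transform. Groups \textbf{13} (2008), arXiv:math/0004042.

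\bibitem{EV} P.~Etingof and A.~Varchenko, \emph{Dynamical Weyl groups and applications}, Adv. Math. \textbf{167} (2002), arXiv:math/0011001.

\bibitem{Ga} F.~Gavarini, \emph{The quantum duality principle}, Ann. Inst. Fourier \textbf{52} (2002), 809--834.

\bibitem{Ja} J.~C. Jantzen, \emph{Lectures on quantum groups}, Graduate Studies in Mathematics, vol.~6, A.M.S., 1996.

\bibitem{Kac} V.~G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Tensor structures arising from affine Lie algebras III, IV}, J. Amer. Math. Soc. \textbf{7} (1994).

\bibitem{Kh} S.~M. Khoroshkin, \emph{Extremal projector and dynamical twist}, Theoret. and Math. Phys. \textbf{139} (2004).

\bibitem{LS} V.~P. Leonov and A.~N. Shiryaev, \emph{On a method of calculation of semi--invariants}, Theory Probab. Appl. \textbf{4} (1959).

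\bibitem{LWX} Q.~Li, Z.~Wang and X.~Xu, \emph{Stokes phenomenon and quantum supergroup $U_q(\mathfrak{gl}(m|n))$}, arXiv:2606.00993.

\bibitem{TV} V.~Tarasov and A.~Varchenko, \emph{Difference equations compatible with trigonometric KZ differential equations}, Int. Math. Res. Not. (2000), no.~15.

\bibitem{TL1} V.~Toledano Laredo, \emph{Quasi--Coxeter algebras, Dynkin diagram cohomology and quantum Weyl groups}, Int. Math. Res. Pap. (2008).

\bibitem{TL2} V.~Toledano Laredo, \emph{Quasi--Coxeter quasitriangular quasibialgebras and the Casimir connection}, arXiv:1601.04076.

\bibitem{TLX} V.~Toledano Laredo and X.~Xu, \emph{Stokes phenomena, Poisson--Lie groups and quantum groups}, arXiv:2202.10298.

\bibitem{To} V.~N. Tolstoy, \emph{Fortieth anniversary of extremal projector method for Lie symmetries}, arXiv:math-ph/0412087.

\bibitem{X1} X.~Xu, \emph{Representations of quantum groups arising from the Stokes phenomenon}, arXiv:2012.15673.

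\bibitem{Zh} D.~P. Zhelobenko, \emph{Extremal cocycles of Weyl groups}, Funct. Anal. Appl. \textbf{21} (1987).

\end{thebibliography}
\end{document}
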